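\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
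\numberwithin{equation}{section}

\title[Simply connected varieties with $c_1=c_2=0$]
{Simply connected varieties with vanishing first and second Chern classes
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over any algebraically closed field of positive characteristic, we exhibit
a simply connected smooth projective variety of Picard number one whose
canonical bundle is trivial and whose second Chern class is zero. Hence
Yau's characterisation of \'etale quotients of abelian varieties fails in
every positive characteristic. We also obtain smooth varieties with trivial
canonical bundle, and smooth Fano varieties, whose second Chern class is
negative.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $X$ be a smooth complex projective variety of dimension $n\ge2$ with
numerically trivial canonical bundle, and let $A$ be an ample divisor on
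it. By Yau's solution of the Calabi conjecture \cite{Yau},
\begin{equation}\label{eq:inequality}
 c_2(X)\cdot A^{n-2}\ge0,
\end{equation}
and equality holds exactly when $X$ has a finite \'etale cover by an
abelian variety (cf.\ \cite{GKP}). In particular, the conditions
$c_1=c_2=0$ force the fundamental group to be infinite and all higher Chern
classes to be numerically trivial.

In characteristics two and three, this characterisation cannot hold word
for word, because of the quasi-hyperelliptic surfaces of
\cite{BombieriMumford}. These surfaces still have infinite fundamental
groups, however, and several results point towards a version of Yau's
theorem in characteristic $p$. An \'etale cover by an abelian variety
exists when $X$ is ordinary with trivial tangent bundle
\cite{MehtaSrinivas}. R\"ossler and Schr\"oer deduce its existence from
$c_1=c_2=0$, assuming that $X$ lifts projectively to characteristic zero
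and that $p$ is large with respect to $n$
\cite[Section~6]{RoesslerSchroeer}. As far as we know, it has remained open
whether the characterisation holds for $p\ge5$, and whether $c_1=c_2=0$ at
least forces the fundamental group to be infinite.

We answer both questions in the negative.

\begin{theoremIntro}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p>0$. There is
a smooth projective variety $X$ over $k$, of dimension $(2p-1)^2-2$ and
Picard number one, such that
\[
 \omega_X\simeq\cO_X,\qquad c_2(X)=0\ \text{ in }\CH^2(X),\qquad
 \pi_1^{\text{\rm\'et}}(X)=1.
\]
Furthermore, $H^1(X,\cO_X)=0$ and $c_3(X)$ is not numerically trivial.
\end{theoremIntro}

The \'etale fundamental group is unchanged by universal homeomorphisms.
Therefore Yau's theorem cannot be rescued by allowing infinitesimal torsors
alongside \'etale covers, as is done in the Beauville--Bogomolov
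decomposition of \cite{PatakfalviZdanowicz}.

We turn to the inequality \eqref{eq:inequality} itself. In characteristic
zero, it holds whenever $K_X$ is nef \cite{Miyaoka} or $-K_X$ is nef
\cite{Ou}. In characteristic $p$, it is violated by Raynaud's surfaces of
general type \cite{Raynaud}. On the other hand, it follows from
\cite{Langer} that it holds for non-uniruled varieties with trivial
canonical bundle when $p$ is large with respect to $n$ (see also
\cite{Takayama} for a conditional statement about Calabi--Yau threefolds).
Our second result shows that, for each $p$, some extra hypothesis is
needed.

\begin{theoremIntro}\label{thm:negative}
Over every algebraically closed field of characteristic $p>0$, there are a
smooth projective variety with trivial canonical bundle and a smooth Fano
variety on which \eqref{eq:inequality} fails for every ample divisor $A$.
Their dimensions are $6p(p-1)-1$ and $6p(p-1)$, respectively.
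\end{theoremIntro}

The same calculation shows that Hirokado's Calabi--Yau threefold in
characteristic three violates \eqref{eq:inequality} for suitable ample
divisors (Proposition~\ref{prop:hirokado}).

Let us describe the variety of Theorem~\ref{thm:main} when $p=2$. Take two
general cubic forms $g,G$ in nine variables, and put
\[
 D:=\sum_{i=1}^9x_i^4\frac{\partial}{\partial x_i},
 \qquad f:=g^2+D(G).
\]
The derivation $D$ defines a regular foliation $\cF$ on the complement
$U\subset\bP^8$ of a finite set. The sextic $H:=V(f)$ is contained in $U$,
and $D(f)=0$. Thus $H$ is the preimage of a projective sevenfold $X$ in the
smooth variety $Z:=U/\cF$:
\[
\begin{tikzcd}[column sep=large]
 H \ar[r,hook] \ar[d,"\pi"'] & U \ar[r,hook] \ar[d,"\varphi"] & \bP^8\\
 X \ar[r,hook] & Z. &
\end{tikzcd}
\]
As $\pi$ is a universal homeomorphism, $X$ is simply connected. It is
smooth, because the sextics $g^2+D(G)$ generate all first-order jets on $Z$
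(Lemma~\ref{lem:jets}). Finally, the hyperplane class descends to a class
$\lambda$ on $X$, and
\[
 c(X)=\frac{(1+\lambda)^9(1-6\lambda)}{(1+6\lambda)(1-3\lambda)}
 =\frac{1+3\lambda-18\lambda^2-132\lambda^3+\cdots}{1+3\lambda-18\lambda^2}
 =1-132\lambda^3+\cdots.
\]
The equation $f$ contributes positively to $2c_2-c_1^2$, while the
foliation contributes negatively. The point is that $X$ can be made smooth
with an equation of small degree compared with that of $D$.

Quotients of projective space by derivations of this shape appear in
Hirokado's work \cite{Hirokado}. The technique of descending a singular
invariant divisor, contained in the regular locus of a foliation, to a
smooth divisor in the quotient is that of Waldron and Witaszek \cite{WW},
who used it to find a Fano fourfold with $H^1(X,\cO_X)\neq0$ in
characteristic two. We also use their method of computing this cohomology
group.

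\subsection*{AI statement}
The construction, the proofs and the text of this article were produced by
an AI model.

\section{Regular foliations in positive characteristic}\label{sec:foliations}

From now on, $k$ is an algebraically closed field of characteristic $p>0$.
Varieties are integral and separated, and Chern classes are taken in the
Chow ring with integer coefficients.

\begin{definition}
Let $U$ be a smooth variety over $k$. A line subbundle $\cF\subset T_U$ is
a \emph{regular rank-one foliation} if it is locally generated by a
derivation $\partial$ whose $p$-th iterate $\partial^p$ is again a section
of $\cF$.
\end{definition}

By Hochschild's formula, $\cF$ then contains the $p$-th iterates of all of
its sections. It is closed under Lie brackets because it has rank one.

\begin{theorem}[{\cite[I, Proposition~1.1]{Ekedahl88}, \cite{Ekedahl87}}]
\label{thm:ekedahl}
Let $\cF$ be a regular rank-one foliation on a smooth variety $U$. The
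functions killed by $\cF$ form the structure sheaf of a smooth variety
$Z=U/\cF$, and the quotient map $\varphi\colon U\to Z$ is finite and flat
of degree $p$, and a universal homeomorphism. The image of
$\varphi^*\Omega^1_Z\to\Omega^1_U$ consists of the one-forms vanishing on
$\cF$.
\end{theorem}

\begin{remark}\label{rem:local}
Let $\Spec B'\subset U$ be an affine open subset, with image
$\Spec B\subset Z$. Suppose that $\cF$ is generated there by a derivation
$\partial$ such that $\partial^p=0$ and $\partial(v)=1$ for some $v\in B'$.
Then
\[
 B'=B\oplus Bv\oplus\cdots\oplus Bv^{p-1}
\]
by \cite[Theorem~27.3]{Matsumura}, and $\partial$ is differentiation with
respect to $v$. Consequently, for every ideal $J\subset B$, the following
sequence is exact:
\begin{equation}\label{eq:local-sequence}
 0\to B/J\to B'/JB'\xrightarrow{\ \partial\ }B'/JB'
 \xrightarrow{\ \partial^{p-1}\ }B/J\to0.
\end{equation}
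\end{remark}

The $p$-th power of a function on $U$ is a function on $Z$, and as such it
may have nonzero differential. We record the standard formula for it (cf.\
\cite[Proposition~5.1]{WW} for $p=2$).

\begin{lemma}\label{lem:powers}
In the situation of Remark~\ref{rem:local}, the form
$d(v^p)\in\Omega^1_{B/k}$ vanishes nowhere, and
\[
 d(a^p)=\partial(a)^p\,d(v^p)\qquad\text{for all }a\in B'.
\]
\end{lemma}

\begin{proof}
Both $B$ and $B'\simeq B[T]/(T^p-v^p)$ are smooth over $k$. The
differential of $T^p-v^p$ is $-d(v^p)$, so the Jacobian criterion gives the
first claim. For the second, write $a=\sum_l a_lv^l$ with $a_l\in B$. Then
$a^p=\sum_l a_l^p(v^p)^l$, and hence
\[
 d(a^p)=\sum_l l\,a_l^p(v^p)^{l-1}\,d(v^p)=\partial(a)^p\,d(v^p).\qedhere
\]
\end{proof}

\section{The construction}\label{sec:construction}

Our varieties depend on two integers $m$ and $N$. Theorem~\ref{thm:main}
will be the case $m=2$ and $N=(2p-1)^2$.

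\begin{construction}\label{construction}
Fix $m\ge1$ and $N\ge4$, and set
\[
 e:=pm-1,\qquad b:=(p-1)m+1,\qquad r:=pb=(p-1)e+2p-1.
\]
Let $S:=k[x_1,\ldots,x_N]$, with graded pieces $S_l$, and write
$\partial_i:=\partial/\partial x_i$ and $y_i:=x_i^{pm}$. The derivation
\[
 D:=\sum_{i=1}^Ny_i\partial_i
\]
raises degrees by $e$. It acts on homogeneous fractions as well, and so it
gives maps $D\colon\cO(l)\to\cO(l+e)$ on $\bP^{N-1}$. A local section
killed by $D$ is called \emph{invariant}.
\end{construction}

Every partial derivative of every $y_i$ is zero. Hence $D$ commutes with
the $\partial_i$, and in multi-index notation
\begin{equation}\label{eq:iterates}
 D^{p-1}=\sum_{|\alpha|=p-1}\frac{(p-1)!}{\alpha!}\,y^\alpha\partial^\alpha,
 \qquad D^p=\sum_i y_i^p\partial_i^p=0.
\end{equation}
For $i\ne j$, the form $\Delta_{ij}:=x_iy_j-x_jy_i$ is invariant of degree
$pm+1$. Put
\[
 U_{ij}:=\{\Delta_{ij}\ne0\}\subset\bP^{N-1},\qquad
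 U:=\bigcup_{i\neq j}U_{ij}.
\]
In other words, $U$ is the locus where the vectors $(x_1,\ldots,x_N)$ and
$(y_1,\ldots,y_N)$ are linearly independent.

\begin{proposition}\label{prop:foliation}
The set $\Sigma:=\bP^{N-1}\setminus U$ is finite, and $D$ defines a regular
rank-one foliation $\cF\simeq\cO_U(-e)$ on $U$.
\end{proposition}

\begin{proof}
On the chart $x_i=1$, the set $\Sigma$ is cut out by the equations
$x_j^{pm}=x_j$ for $j\ne i$. Thus it is finite.

We regard $D$ as a section of $T_U(e)$. Since $x_i$ divides $\Delta_{ij}$,
it does not vanish on $U_{ij}$, and we may define there
\begin{equation}\label{eq:coordinates}
 u:=\Delta_{ij}/y_i,\qquad v:=(u/x_i)^e,\qquad\partial:=u^{-e}D.
\end{equation}
Here $u$ is an invariant generator of $\cO(1)$, while $v$ is a function and
$\partial$ is a vector field. As $e\equiv-1\pmod p$, we have
$D(x_i^{-e})=1$. Therefore
\[
 D(v)=u^e,\qquad\partial(v)=1,\qquad\partial^p=u^{-pe}D^p=0.
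\]
So $D$ vanishes nowhere on $U$, and the line subbundle that it spans is a
foliation.
\end{proof}

Let $\varphi\colon U\to Z:=U/\cF$ be the quotient. The proof above shows
that Remark~\ref{rem:local} applies to each $U_{ij}$.

\begin{lemma}\label{lem:line-bundle}
The invariant sections of $\cO_U(1)$ form a line bundle $L$ on $Z$, and
$\varphi^*L\simeq\cO_U(1)$. For every $l\in\bZ$, the sheaf of invariant
sections of $\cO_U(l)$ is $L^{l}$.
\end{lemma}

\begin{proof}
On $U_{ij}$, a local section of $\cO(l)$ has the form $au^l$ for a unique
function $a$, and $D(au^l)=D(a)u^l$. The invariant sections thus form the
free $\cO_Z$-module generated by $u^l$.
\end{proof}

Consider now
\[
 W:=\{\,g^p+D^{p-1}(G)\mid g\in S_b,\ G\in S_{2p-1}\,\}\subset S_r.
\]
This is a linear subspace, since $k$ is perfect. Its elements are invariant
by \eqref{eq:iterates}, so $W\subset H^0(Z,L^r)$. The following lemma is
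the main step of the construction. The $p$-th powers account for one
cotangent direction on $Z$, and the forms $D^{p-1}(G)$ supply the others.

\begin{lemma}\label{lem:jets}
For every closed point $z\in Z$, the map
$W\to L^r\otimes\cO_{Z,z}/\fm_z^2$ is surjective.
\end{lemma}

\begin{proof}
Let $P\in U$ be the point above $z$, and represent it by a vector
$a\in k^N$. Set $w:=(a_1^{pm},\ldots,a_N^{pm})$. As $a$ and $w$ are
linearly independent, there is a basis
$\xi,\eta,\zeta_1,\ldots,\zeta_{N-2}$ of $S_1$ such that
\[
 \xi(a+sw)=1,\qquad\eta(a+sw)=s,\qquad\zeta_j(a+sw)=0
 \qquad\text{for all }s\in k.
\]
We will use the following elements of $W$:
\[
 \xi^r=(\xi^b)^p,\qquad \xi^{r-p}\eta^p=(\xi^{b-1}\eta)^p,\qquad
 f_j:=D^{p-1}(h\zeta_j),\quad\text{where }h:=\xi^{p-1}\eta^{p-1}.
\]

\medskip
\noindent\textbf{The linear term of $f_j$.}
The form $D(\zeta_j)$ is a linear combination of the $y_i$, so it is a
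$p$-th power. In particular $D^2(\zeta_j)=0$, and the Leibniz rule gives
\[
 f_j=D^{p-1}(h)\,\zeta_j+(p-1)D^{p-2}(h)\,D(\zeta_j).
\]
The value of $D(\zeta_j)$ at $a$ is $\zeta_j(w)=0$. Being a $p$-th power,
$D(\zeta_j)$ therefore vanishes to order at least two at $a\in\bA^N$. By
\eqref{eq:iterates}, the value of $D^{p-1}(h)$ at $a$ is the $(p-1)$-st
derivative of $h(a+sw)=s^{p-1}$ with respect to $s$, which is $(p-1)!=-1$.
We conclude that
\begin{equation}\label{eq:linear-term}
 f_j\equiv-\zeta_j\pmod{\fm_a^2}.
\end{equation}

\medskip
\noindent\textbf{Local parameters on $Z$.}
The section $\xi^r$ generates $L^r$ at $z$. Dividing our elements of $W$ by
it, we obtain the functions
\[
 1,\quad t_0^p,\quad t_1,\ldots,t_{N-2}\ \in\cO_{Z,z},
 \qquad\text{where }t_0:=\eta/\xi,\quad t_j:=f_j/\xi^r.
\]
By \eqref{eq:linear-term}, the functions $t_0,t_1,\ldots,t_{N-2}$ form a
regular system of parameters of $\cO_{U,P}$. Hence the ideal
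$J:=(t_0^p,t_1,\ldots,t_{N-2})\subset\cO_{Z,z}$ satisfies
$\dim_k\cO_{U,P}/J\cO_{U,P}=p$. But $\cO_{U,P}$ is free of rank $p$ over
$\cO_{Z,z}$, so $\dim_k\cO_{Z,z}/J=1$. Thus $J=\fm_z$, and the functions
displayed above span $\cO_{Z,z}/\fm_z^2$.
\end{proof}

For the remainder of this section we assume that $N\ge5$. We fix a general
$f\in W$, and denote by $H\subset\bP^{N-1}$ and $X\subset Z$ its zero
schemes.

\begin{proposition}\label{prop:smooth}
The scheme $X$ is a smooth projective variety of dimension $N-2$, and
$L|_X$ is ample. The hypersurface $H$ is contained in $U$, and $\varphi$
restricts to a finite flat universal homeomorphism $\pi\colon H\to X$ of
degree $p$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:jets}, vanishing to order two at a given point of $Z$
imposes $\dim Z+1$ independent linear conditions on $W$. The pairs in
$Z\times W$ for which this happens therefore form a closed subset of
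dimension less than $\dim W$. It cannot dominate $W$, so $X$ is smooth.

Since $W$ contains all the $x_i^r$, its general element vanishes at no
point of the finite set $\Sigma$. Thus $H=\varphi^{-1}(X)$, and the
properties of $\pi$ are inherited from $\varphi$. As $H$ is proper and
connected, so is $X$. In particular, $X$ is integral. Finally,
$\pi^*(L|_X)\simeq\cO_H(1)$, and ampleness descends along finite surjective
morphisms of proper schemes \cite[Tag~0B5V]{Stacks}.
\end{proof}

\begin{proposition}\label{prop:lefschetz}
The variety $X$ is simply connected and has Picard number one.
\end{proposition}

\begin{proof}
Any hypersurface of dimension at least three in projective space, singular
or not, has trivial \'etale fundamental group and Picard group $\bZ$
\cite[XII, Corollaires~3.5 and~3.7]{SGA2}. The universal homeomorphism
$\pi$ identifies the fundamental groups of $H$ and $X$
\cite[IX, Th\'eor\`eme~4.10]{SGA1}. Taking norms shows that the kernel of
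$\pi^*\colon\Pic X\to\Pic H$ is killed by $p$, so $\Pic X$ has rank one.
\end{proof}

We compute $H^1(X,\cO_X)$ by the method of \cite[Section~4]{WW}.

\begin{proposition}\label{prop:cohomology}
If $m=2$ and $N\ge2p$, then $H^1(X,\cO_X)=0$ and $H^2(X,\cO_X)\ne0$.
\end{proposition}

\begin{proof}
Here $b=e=2p-1$ and $r=pe$. The sequence
\[
 0\to\cO_X\to\pi_*\cO_H\xrightarrow{\ D\ }\pi_*\cO_H(e)
 \xrightarrow{\ D^{p-1}\ }L^{pe}|_X\to0
\]
is exact, because trivialising by powers of $u$ turns it into
\eqref{eq:local-sequence}. As $\dim H\ge3$, the sheaves $\cO_H(l)$ have no
cohomology in degrees one and two, and their global sections are
$(S/fS)_l$. It follows that $H^1(X,\cO_X)$ is the kernel, and
$H^2(X,\cO_X)$ is the cokernel, of
\[
 D^{p-1}\colon S_e\longrightarrow H^0(X,L^{pe}|_X)\subset S_{pe}/kf.
\]

Let $I:=(y_1,\ldots,y_N)\subset S$, so that $D^{p-1}(S_e)\subset I$. There
are at least two squarefree monomials of degree $e$. Their $p$-th powers
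belong to $W$ and are linearly independent modulo $I$. Hence they do not
all lie in $I+kf$, and the cokernel is nonzero. Moreover $f\notin I$,
because $f$ is general.

Suppose that $G\in S_e$ lies in the kernel. Then
$D^{p-1}(G)\in I\cap kf=0$. For $|\alpha|=p-1$, the form $\partial^\alpha G$
has degree $p$, whereas $y_i=x_i^{2p}$. Thus the terms
$y^\alpha\partial^\alpha G$ in \eqref{eq:iterates} have no monomials in
common, and all the $\partial^\alpha G$ vanish. Iterating Euler's formula,
we get
\[
 0=\sum_{|\alpha|=p-1}\frac{(p-1)!}{\alpha!}\,x^\alpha\partial^\alpha G
  =(2p-1)(2p-2)\cdots(p+1)\,G=-G.\qedhere
\]
\end{proof}

\section{The Chern class calculation}\label{sec:chern}

We keep the notation of Section~\ref{sec:construction}. Pulling back to $U$
would determine the Chern classes only up to $p$-torsion, so we describe
the cotangent bundle on $Z$ itself. The next proposition holds for all
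$m\ge1$ and $N\ge4$.

\begin{proposition}\label{prop:cotangent}
There are exact sequences of vector bundles on $Z$
\begin{gather*}
 0\to\cK\to(L^{-1})^{\oplus N}\xrightarrow{\ \tau\ }L^e\to0,\qquad
 0\to\cN\to\cK\xrightarrow{\ \sigma\ }\cO_Z\to0,\\
 0\to L^{pe}\xrightarrow{\ \beta\ }\Omega^1_Z\xrightarrow{\ \rho\ }\cN\to0.
\end{gather*}
Consequently, in the Grothendieck group of vector bundles on $Z$,
\begin{equation}\label{eq:K-class}
 [T_Z]=N[L]+[L^{-pe}]-[L^{-e}]-[\cO_Z].
\end{equation}
\end{proposition}

\begin{proof}
We construct the four maps in turn.

\medskip
\noindent\textbf{The maps $\tau$ and $\sigma$.}
The $y_i$ are sections of $L^{e+1}$ without common zeros. Hence
$\tau(a_1,\ldots,a_N):=\sum a_iy_i$ is surjective, and we let $\cK$ be its
kernel. For a local section $(a_i)$ of $\cK$, we have
$D(\sum a_ix_i)=\sum a_iy_i=0$. Thus $\sigma(a_1,\ldots,a_N):=\sum a_ix_i$
defines a map $\cK\to\cO_Z$. On $\varphi(U_{ij})$, the section whose only
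nonzero entries are $a_i=y_j/\Delta_{ij}$ and $a_j=-y_i/\Delta_{ij}$ lies
in $\cK$ and is sent to $1$. So $\sigma$ is surjective, and its kernel
$\cN$ is locally free of rank $N-2$.

\medskip
\noindent\textbf{The map $\rho$.}
Let $a$ be a local function on $Z$, viewed as an invariant homogeneous
fraction of degree zero. Since $D$ commutes with $\partial_i$, the fraction
$\partial_ia$ is a section of $L^{-1}$. We have
$\sum y_i\partial_ia=D(a)=0$, and $\sum x_i\partial_ia=0$ by Euler's
formula. Therefore
\[
 \rho(da):=(\partial_1a,\ldots,\partial_Na)
\]
defines a map $\Omega^1_Z\to\cN$. The Euler sequence identifies
$\Omega^1_U$ with the subbundle of $\cO_U(-1)^{\oplus N}$ given by
$\sum a_ix_i=0$. Under this identification, $\varphi^*\cN$ consists of the
one-forms vanishing on $\cF$, and $\varphi^*\rho$ is the pullback of
differential forms. By Theorem~\ref{thm:ekedahl}, the map $\varphi^*\rho$
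is surjective. Since $\varphi$ is faithfully flat, $\rho$ is surjective
too, and its kernel is a line subbundle of $\Omega^1_Z$.

\medskip
\noindent\textbf{The map $\beta$.}
With $u$, $v$ and $\partial$ as in \eqref{eq:coordinates}, define
$\beta(u^{pe}):=d(v^p)$ on $\varphi(U_{ij})$. Let $u'$ and $v'$ belong to a
second chart. On the overlap we have $\partial(v')=(u'/u)^e$, so
Lemma~\ref{lem:powers} yields
\[
 d(v'^p)=(u'/u)^{pe}\,d(v^p).
\]
Thus the local definitions glue. By the same lemma, $\beta$ vanishes
nowhere. Finally $\rho\circ\beta=0$, because $\partial_l(v^p)=0$ for all
$l$. Hence $\beta$ is an isomorphism onto $\ker\rho$.
\end{proof}

Assume again that $N\ge5$, and write $\lambda:=c_1(L|_X)$.

\begin{proposition}\label{prop:chern}
Write $N=2p(p-1)m+1+\iota$ with $\iota\in\bZ$. Then
$\omega_X\simeq L^{-\iota}|_X$, and
\begin{equation}\label{eq:c2}
 c_2(X)=\left(\frac{\iota(\iota-1)}2-p^2(p-1)\,m(m-2)\right)\lambda^2
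 \qquad\text{in }\CH^2(X).
\end{equation}
If $\iota=0$, then $c_3(X)$ is a negative integer multiple of $\lambda^3$.
\end{proposition}

\begin{proof}
Note that $N_0:=2p(p-1)m+1$ equals $r+(p-1)e$. The normal bundle of $X$ in
$Z$ is $L^r|_X$. By \eqref{eq:K-class}, the determinant of $T_X$ is
therefore the power of $L|_X$ with exponent $N-pe+e-r=\iota$, and
\[
 c(X)=(1+\lambda)^\iota\,Q(\lambda),\qquad\text{where }
 Q(T):=\frac{(1+T)^{N_0}(1-peT)}{(1+rT)(1-eT)}\in\bZ[[T]].
\]
Put $s_j:=N_0+(-pe)^j-(-e)^j-r^j$, so that
$\log Q=\sum_{j\ge1}(-1)^{j-1}s_jT^j/j$. Since $s_1=0$, we obtain
\[
 Q(T)=1-\frac{s_2}2\,T^2+\frac{s_3}3\,T^3+\cdots.
\]
Using $(p+1)e+1=p\bigl((p+1)m-1\bigr)$ and $r-1=(p-1)(pm+1)$, we find
\begin{align*}
 s_2&=(p-1)e\bigl((p+1)e+1\bigr)-r(r-1)\\
 &=p(p-1)\Bigl((pm-1)\bigl((p+1)m-1\bigr)-\bigl((p-1)m+1\bigr)(pm+1)\Bigr)\\
 &=2p^2(p-1)\,m(m-2).
\end{align*}
This proves \eqref{eq:c2}. The last claim holds because
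\[
 s_3=(r-r^3)+\bigl((p-1)e-(p^3-1)e^3\bigr)<0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $m=2$ and $\iota=0$, that is, $N=(2p-1)^2$. By
Propositions~\ref{prop:smooth}, \ref{prop:lefschetz}
and~\ref{prop:cohomology}, the variety $X$ is smooth, projective and simply
connected, of dimension $N-2$ and Picard number one, with $H^1(X,\cO_X)=0$.
Proposition~\ref{prop:chern} gives $\omega_X\simeq\cO_X$ and $c_2(X)=0$.
It also gives $c_3(X)\cdot\lambda^{N-5}<0$, since $\lambda$ is ample.
\end{proof}

\begin{remark}
The variety of Theorem~\ref{thm:main} is covered by rational curves.
Indeed, $H\subset\bP^{N-1}$ has degree $r\le N-2$, so it contains a line
through each of its points. Moreover, $X$ is not the special fibre of a
smooth projective scheme over a discrete valuation ring of mixed
characteristic. The geometric generic fibre would have $c_1=c_2=0$ and
$c_3\ne0$ in rational $\ell$-adic cohomology, contrary to Yau's theorem.
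\end{remark}

\begin{remark}
Products of $X$ with abelian varieties have $c_1=c_2=0$ and numerically
nontrivial $c_3$, so Yau's characterisation fails in every dimension at
least $(2p-1)^2-2$. We do not know the smallest dimension of a simply
connected example. By Proposition~\ref{prop:cohomology}, our variety has
$H^2(X,\cO_X)\ne0$, and we do not know whether there is an example with
$H^i(X,\cO_X)=0$ for all $0<i<\dim X$.
\end{remark}

\section{Varieties with negative second Chern class}\label{sec:negative}

For $m\geq3$ and small $\iota\geq 0$, the coefficient in \eqref{eq:c2} is
negative. This yields our second theorem.

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
Take $m=3$ and $\iota\in\{0,1\}$. By Propositions~\ref{prop:smooth}
and~\ref{prop:chern}, the variety $X$ is smooth and projective of dimension
$n=6p(p-1)-1+\iota$. Its canonical bundle is trivial if $\iota=0$, and it
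is Fano if $\iota=1$. In both cases,
\[
 c_2(X)\cdot A^{n-2}=-3p^2(p-1)\,\lambda^2\cdot A^{n-2}<0
\]
for every ample divisor $A$.
\end{proof}

We finish with a threefold. Let $p=3$, $m=1$ and $N=4$. On the chart
$x_4=1$, the foliation is generated by
$\sum_{i=1}^3(x_i^3-x_i)\partial_i$, and $\Sigma$ consists of the forty
$\mathbb F_3$-points of $\bP^3$. Hirokado \cite{Hirokado} proved that the
foliation extends to a regular one on the blow-up of $\bP^3$ along
$\Sigma$, and that the quotient $Y$ is a smooth projective threefold with
$\omega_Y\simeq\cO_Y$ and $H^1(Y,\cO_Y)=H^2(Y,\cO_Y)=0$. It contains $Z$ as
an open subset. We have not seen the following consequence recorded.

\begin{proposition}\label{prop:hirokado}
There is an ample divisor $A$ on $Y$ such that $c_2(Y)\cdot A<0$.
\end{proposition}

\begin{proof}
The morphism $[x_1^3:\cdots:x_4^3]$ from the blow-up to $\bP^3$ factors
through $Y$. Let $M$ be the pullback to $Y$ of a general plane. Then $M$ is
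a nef divisor contained in $Z$, and $\varphi^*M=3\Pi$ for a plane
$\Pi\subset U$. As $\varphi$ is finite and flat of degree three, it follows
that $\varphi_*[\Pi]=[M]$. By \eqref{eq:K-class}, the total Chern class of
$\varphi^*T_Z|_\Pi$ is
\[
 \frac{(1+h)^4(1-6h)}{1-2h}=1-18h^2,
\]
where $h$ is the class of a line in $\Pi$. The projection formula now gives
$c_2(Y)\cdot M=-18$. For any ample divisor $A_0$, the ample divisor
$A:=A_0+jM$ has the required property once $j$ is large.
\end{proof}

\begin{thebibliography}{GKP16}

\bibitem[BM76]{BombieriMumford}
E.~Bombieri and D.~Mumford,
\emph{Enriques' classification of surfaces in char.~$p$, III},
Invent. Math. \textbf{35} (1976), 197--232.

\bibitem[Eke87]{Ekedahl87}
T.~Ekedahl,
\emph{Foliations and inseparable morphisms},
Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46},
Part~2, Amer. Math. Soc., 1987, 139--149.

\bibitem[Eke88]{Ekedahl88}
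T.~Ekedahl,
\emph{Canonical models of surfaces of general type in positive
characteristic},
Publ. Math. IH\'ES \textbf{67} (1988), 97--144.

\bibitem[GKP16]{GKP}
D.~Greb, S.~Kebekus and T.~Peternell,
\emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat
sheaves, and quotients of abelian varieties},
Duke Math. J. \textbf{165} (2016), 1965--2004.

\bibitem[Hir99]{Hirokado}
M.~Hirokado,
\emph{A non-liftable Calabi--Yau threefold in characteristic $3$},
Tohoku Math. J. \textbf{51} (1999), 479--487.

\bibitem[Lan15]{Langer}
A.~Langer,
\emph{Generic positivity and foliations in positive characteristic},
Adv. Math. \textbf{277} (2015), 1--23.

\bibitem[Mat86]{Matsumura}
H.~Matsumura,
\emph{Commutative ring theory},
Cambridge University Press, 1986.

\bibitem[MS87]{MehtaSrinivas}
V.~B.~Mehta and V.~Srinivas,
\emph{Varieties in positive characteristic with trivial tangent bundle},
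Compositio Math. \textbf{64} (1987), 191--212.

\bibitem[Miy87]{Miyaoka}
Y.~Miyaoka,
\emph{The Chern classes and Kodaira dimension of a minimal variety},
Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10}, 1987,
449--476.

\bibitem[Ou17]{Ou}
W.~Ou,
\emph{On generic nefness of tangent sheaves},
arXiv:1703.03175.

\bibitem[PZ19]{PatakfalviZdanowicz}
Zs.~Patakfalvi and M.~Zdanowicz,
\emph{On the Beauville--Bogomolov decomposition in characteristic $p\ge0$},
arXiv:1912.12742.

\bibitem[Ray78]{Raynaud}
M.~Raynaud,
\emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$},
C.~P.~Ramanujam: a tribute, Springer, 1978, 273--278.

\bibitem[RS25]{RoesslerSchroeer}
D.~R\"ossler and S.~Schr\"oer,
\emph{Varieties with free tangent sheaves},
arXiv:2503.12585.

\bibitem[SGA1]{SGA1}
A.~Grothendieck,
\emph{Rev\^etements \'etales et groupe fondamental},
Lecture Notes in Math. \textbf{224}, Springer, 1971.

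\bibitem[SGA2]{SGA2}
A.~Grothendieck,
\emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de
Lefschetz locaux et globaux},
North-Holland, 1968.

\bibitem[Sta]{Stacks}
The Stacks Project Authors,
\emph{The Stacks Project},
\url{https://stacks.math.columbia.edu}.

\bibitem[Tak13]{Takayama}
Y.~Takayama,
\emph{On Kodaira type vanishing for Calabi--Yau threefolds in positive
characteristic},
arXiv:1308.4228.

\bibitem[WW26]{WW}
J.~Waldron and J.~Witaszek,
\emph{An irregular smooth Fano fourfold in positive characteristic},
arXiv:2609.29924.

\bibitem[Yau78]{Yau}
S.-T.~Yau,
\emph{On the Ricci curvature of a compact K\"ahler manifold and the complex
Monge--Amp\`ere equation, I},
Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
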